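\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[ruled,linesnumbered]{algorithm2e}
\usepackage[authoryear,round]{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\DeclareMathOperator{\Tr}{Tr}
\newcommand{\tO}{\widetilde O}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Near-quadratic Monte Carlo estimation of partition functions\\ for classical and quantum ferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a randomised algorithm that estimates the partition function of the ferromagnetic Ising model within relative error $\eps$, on any graph with $n$ vertices and $m$ edges, in time $\tO(m+n^2/\eps^2)$. The bound is uniform over all nonnegative couplings and fields, so it covers zero field and critical temperatures. For dense graphs and fixed $\eps$ it is nearly linear in the size of the input. We deduce it from a classical algorithm for the quantum ferromagnets of \citet{BG17}, which include the transverse-field Ising and XY models. That algorithm takes time $\tO(n+m+W^2/\eps^2)$, where $W$ is the total coupling strength multiplied by the inverse temperature $\beta$. For bounded couplings and $\beta\ge1$ this is at most $\tO(n^4\beta^2\eps^{-2})$, against the previous $\tO(n^{22}\beta^{11}\eps^{-6})$. The algorithm is one run of annealed importance sampling in the external field, and its analysis uses no bound on a mixing time.
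\end{abstract}

\section{Introduction}

Ferromagnets are among the few interacting spin systems whose partition function can be approximated in polynomial time on every graph and at every temperature. Let $(V,E)$ be a simple graph with $n$ vertices and $m$ edges, place a qubit at each vertex, and write $\sigma_v^x,\sigma_v^y,\sigma_v^z$ for the Pauli matrices at $v$. We consider
\begin{equation}\label{eq:H}
H=\sum_{uv\in E}\big(J_{uv}\sigma_u^x\sigma_v^x+K_{uv}\sigma_u^y\sigma_v^y\big)+\sum_{v\in V}\big(h_v\sigma_v^x+\Gamma_v\sigma_v^z\big),
\qquad |K_{uv}|\le J_{uv},\quad h_v\ge0,\quad \Gamma_v\in\mathbb R .
\end{equation}
The factor $-\beta$ has been absorbed into $H$, so the partition function and the total coupling are
\[
Z:=\Tr e^{H},\qquad W:=\sum_{uv\in E}J_{uv}+\sum_{v\in V}h_v .
\]
The choice $K=J$ gives the XY model, and $K=0$ gives the transverse-field Ising model. When $K=0$ and $\Gamma=0$ all terms commute, and $Z$ is the classical Ising partition function
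\begin{equation}\label{eq:ising}
Z=\sum_{\sigma\in\{-1,1\}^V}\exp\Big(\sum_{uv\in E}J_{uv}\sigma_u\sigma_v+\sum_{v\in V}h_v\sigma_v\Big).
\end{equation}

\citet{JS93} showed that \eqref{eq:ising} can be estimated within relative error $\eps$ in polynomial time. \citet{Br15} and \citet{BG17} extended this to quantum models. The degree of the polynomial is much less well understood. On sparse graphs at high temperature a sample costs $\tO(n)$, and simulated annealing estimates $Z$ in time $\tO(n^2/\eps^2)$ \citep{SVV09}. It has remained open whether this cost can be attained at all temperatures, where near-linear samplers are not available. To our knowledge the best general bounds are cubic in the classical case and of degree $22$ in the quantum case; see Section~\ref{sec:art}.

Our first result is an algorithm for \eqref{eq:H} with running time $\tO(n+m+W^2/\eps^2)$, in which the fields $\Gamma_v$ enter only through logarithms (Theorem~\ref{thm:quantum}). Our second result is that \eqref{eq:ising} can be estimated in time $\tO(m+n^2/\eps^2)$ whatever the couplings (Theorem~\ref{thm:classical}), which answers the question above. Neither algorithm draws independent samples or waits for a chain to mix. Annealing only requires the chain to carry probability from each distribution on the annealing path to the next one. When the annealed parameter is the external field, we show that this can be done with a current that never exceeds the equilibrium flux on any transition of a suitable chain.

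\section{Ratio estimation with annealed jump processes}\label{sec:ais}

We use a continuous-time form of annealed importance sampling (AIS), due to \citet{Ja97}, \citet{Cr98} and \citet{Ne01}. Let $\Omega$ be a finite set, and let $w_t:\Omega\to(0,\infty)$ be continuously differentiable in $t\in[0,\tau]$. Put $z_t:=\sum_xw_t(x)$ and $\pi_t:=w_t/z_t$. The aim is to estimate $R:=z_\tau/z_0$.

Let $q_t(x,y)\ge0$, $x\ne y$, be jump rates that are continuous in $t$, and call $F_t(x,y):=\pi_t(x)q_t(x,y)$ the flux. Sums over $x,y$ run over ordered pairs of distinct states. We need two conditions.
\begin{itemize}
\item[(\textbf{A1})] For all $t$, the flux $F_t$ is symmetric and $\sum_{x,y}F_t(x,y)\le\Phi$.
\item[(\textbf{A2})] There is an antisymmetric \emph{current} $j_t(x,y)$, continuous in $t$, such that $|j_t(x,y)|\le F_t(x,y)$ and
\[
\frac{\mathrm d}{\mathrm dt}\pi_t(f)=\sum_{x,y}j_t(x,y)\big(f(y)-f(x)\big)\qquad\text{for all }f:\Omega\to\mathbb R .
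\]
\end{itemize}

\begin{algorithm}[ht]
\caption{$\mathrm{AIS}(x_0,T)$}\label{alg:ais}
Run the jump process with rates $Tq_t$ on $[0,\tau]$, starting from $x_0$\;
Let $t_1<\dots<t_{\mathcal J}$ be its jump times, and $x_i$ the state entered at time $t_i$\;
\Return $\displaystyle \hat R=\frac{w_\tau(x_{\mathcal J})}{w_0(x_0)}\prod_{i=1}^{\mathcal J}\frac{w_{t_i}(x_{i-1})}{w_{t_i}(x_i)}$\;
\end{algorithm}

\begin{prop}\label{prop:ais}
Assume (A1) and (A2). Let $T\ge2$ and $\gamma:=\sqrt{8\Phi\tau/T}$. If $x_0\sim\pi_0$, then Algorithm~\ref{alg:ais} satisfies
\[
\mathbb E\big|\hat R/R-1\big|\le\gamma,\qquad \mathbb P\big(\mathcal J>20\,T\Phi\tau\big)\le\frac1{20}+\frac\gamma4 .
\]
\end{prop}

Thus $O(1+\Phi^2\tau^2/\eps^2)$ jumps suffice for relative error $\eps$. The current is needed only in the analysis.

\begin{rem}
The proof compares the simulated process with one that follows $\pi_t$ exactly. This method is that of \citet{GTC25} for Langevin dynamics, and \citet{He26} develop a transport analysis of annealing on finite spaces. Proposition~\ref{prop:ais} is a variant of these results in which we also count jumps. The new work lies in finding a path and a chain for \eqref{eq:H} that satisfy (A1) and (A2) with $\Phi\tau=\tO(W)$, and whose jumps can be simulated in polylogarithmic time.
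\end{rem}

\section{Application to ferromagnets}

\subsection{State of the art}\label{sec:art}

The algorithm of \citet{JS93} anneals the external field in the subgraph expansion of \eqref{eq:ising}, and relies on rapid mixing at each value of the field. \citet{GJ18} proved rapid mixing of the random-cluster dynamics. \citet{CZ23} gave a near-linear sampler when the field is bounded away from zero. At zero field, \citet{FGZ26} recently obtained a sampler with running time $\tO(m+n^2)$ at any fixed temperature. The standard reductions from counting to sampling use of the order of $n/\eps^2$ samples even on sparse graphs, so this leads to a cubic cost for $Z$.

Smaller costs are known in other settings. \citet{CCLZ26} count in subquadratic time for weakly coupled systems of bounded degree. \citet{MY26} obtain $\tO(n^2/\eps^2)$ for the monomer--dimer model at fixed activity, also from a single annealing trajectory, by means of mixing estimates.

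For quantum models, take couplings of size at most one and $\beta\ge1$. \citet{Br15} reduced the transverse-field Ising model to \eqref{eq:ising}, with a running time of degree $59$ in $n$. \citet{BG17} reduced \eqref{eq:H} with $h=0$ to counting perfect matchings. With the Trotter bounds of \citet{CS21}, their algorithm takes time $\tO(n^{92}\beta^{46}\eps^{-25})$. \citet{RT25} lowered this to $\tO(n^{22}\beta^{11}\eps^{-6})$ by bounding the mixing time of an operator-loop chain. These algorithms all pay polynomially for the number of imaginary-time slices. We pay only polylogarithmically, and can therefore choose that number generously.

\subsection{Annealing in the external field}\label{sec:setup}

We first remove $h$. Add a qubit $0$ with $\Gamma_0=0$, and replace each $h_v\sigma^x_v$ by $h_v\sigma_0^x\sigma_v^x$. The new operator commutes with $\sigma_0^x$, and its restrictions to $\sigma_0^x=\pm1$ are conjugate under $\prod_{v\in V}\sigma_v^z$. Hence $Z$ is doubled, $W$ is unchanged, and at most $n$ edges are added. From now on $h=0$. We also assume $W>0$, since otherwise $Z=\prod_v2\cosh\Gamma_v$.

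Let $\sigma^+=|0\rangle\langle1|$ and $\sigma^-=|1\rangle\langle0|$. Then
\[
J\sigma^x_u\sigma^x_v+K\sigma^y_u\sigma^y_v=(J-K)(\sigma_u^+\sigma_v^++\sigma_u^-\sigma_v^-)+(J+K)(\sigma_u^+\sigma_v^-+\sigma_u^-\sigma_v^+).
\]
After dropping zero terms, the first sum in \eqref{eq:H} is therefore $\sum_{k=1}^Mb_kO_k$, with $M\le4m$, $b_k>0$ and $\sum_kb_k=4W$. Each $O_k$ is a product of two matrices $\sigma^\pm$ on distinct qubits.

For $\eps\in(0,1/2]$ and a large absolute constant $C\ge4$, set
\begin{gather*}
B:=4W+\sum_v|\Gamma_v|,\qquad \Lambda:=\lceil C(n+m+B)/\eps\rceil,\qquad L:=\Lambda^{16},\qquad N:=LM,\\
\tau:=8\log\Lambda,\qquad s=s(t):=\Lambda^6e^{-t},\qquad H_t:=H+s\sum_v\sigma_v^x .
\end{gather*}
The auxiliary field $s$ decreases from $\Lambda^6$ to $\Lambda^{-2}$. We call $1,\dots,N$ \emph{slots}, extend $b_k$ and $O_k$ to them with period $M$, and put $\delta_k:=b_k/L$. Thus $\sum_{k=1}^N\delta_k=4W$. The two factors of $O_k$, labelled by the slot $k$, are its \emph{halves}. We write them $o$ and $\bar o$.

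\subsection*{Choice of $w_t$}

Define the $2\times2$ matrices $g_v:=I+(\Gamma_v\sigma^z+s\sigma^x)/N$, which have positive entries, and let $g:=\bigotimes_vg_v$. For a set $\mathcal S$ of halves, let $O_k^{\mathcal S}$ be the product of the halves of slot $k$ that belong to $\mathcal S$, and put
\[
\omega_t(\mathcal S):=\Tr\big(O_1^{\mathcal S}g\,O_2^{\mathcal S}g\cdots O_N^{\mathcal S}g\big).
\]
The state space $\Omega$ consists of all sets $x$ of slots. We identify $x$ with the set of all halves of its slots, write $\delta^x:=\prod_{k\in x}\delta_k$, and define
\begin{equation}\label{eq:w}
w_t(x):=\delta^x\omega_t(x),\qquad\text{so that}\qquad z_t=\Tr\prod_{k=1}^N\big[(I+\delta_kO_k)g\big].
\end{equation}

The trace $\omega_t(\mathcal S)$ factorises over the qubits. Suppose the halves of $\mathcal S$ on qubit $v$ are $|i_a\rangle\langle1-i_a|$, $a=1,\dots,p$, at slots $k_1<\dots<k_p$. They cut the cycle of slots into $p$ \emph{gaps}, of lengths $\ell_a=k_{a+1}-k_a\ge1$, where $k_{p+1}=k_1+N$. With $i_{p+1}=i_1$, the factor of $v$ is
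\begin{equation}\label{eq:gaps}
\prod_{a=1}^p\langle1-i_a|\,g_v^{\ell_a}\,|i_{a+1}\rangle\quad\text{if }p\ge1,\qquad\qquad \Tr g_v^N\quad\text{if }p=0 .
\end{equation}
In particular all weights are positive.

\subsection*{Choice of $q_t$}

For a half $o$ of a slot $k\notin x$, put $r_t(x,o):=\omega_t(x+o)/\omega_t(x)$, where $+$ denotes adjoining an element. The process inserts or deletes one slot at a time, at rates
\begin{equation}\label{eq:rates}
q_t(x,x+k):=\delta_k\big(r_t(x,o)+r_t(x,\bar o)\big),\qquad q_t(x+k,x):=\frac1{r_t(x,o)}+\frac1{r_t(x,\bar o)} .
\end{equation}
Since $o$ and $\bar o$ act on different qubits,
\begin{equation}\label{eq:local}
w_t(x+k)=w_t(x)\,\delta_k\,r_t(x,o)\,r_t(x,\bar o),
\end{equation}
so the flux is symmetric. This process is a relative of the worm algorithm \citep{PST98}. It has many worm ends, created by the field $s$, and their positions have been summed out.

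At $t=0$ the field is so strong that the slots are almost independent. With $\lambda_v:=\sqrt{\Gamma_v^2+s^2}$ evaluated at $t=0$, we approximate $z_0$ by
\[
\tilde z:=\prod_v(1+\lambda_v/N)^N\prod_{k=1}^M(1+\delta_k/4)^L .
\]
We approximate $\pi_0$ by the law $\tilde\pi$ that includes each slot $k$ independently with probability $\delta_k/(4+\delta_k)$.

\begin{algorithm}[ht]
\caption{AIS for ferromagnets}\label{alg:main}
Set $\Phi=32W$ and $T=\max\{2,\,12800\,\Phi\tau/\eps^2\}$\;
Sample $x_0\sim\tilde\pi$\;
Compute $\hat R\leftarrow\mathrm{AIS}(x_0,T)$ with \eqref{eq:w} and \eqref{eq:rates}, giving up after more than $20\,T\Phi\tau$ jumps\;
\Return $\hat Z=\tilde z\hat R$\;
\end{algorithm}

\section{Accuracy and running time}

We count real arithmetic operations, evaluations of elementary functions and draws of uniform random variables at unit cost. Constants implied by $O(\cdot)$ are absolute. The proofs are in the appendices.

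\begin{thm}\label{thm:quantum}
There is a randomised algorithm which, given any $H$ of the form \eqref{eq:H} and $\eps\in(0,1/2]$, returns $\hat Z$ with $\mathbb P(|\hat Z/Z-1|\le\eps)\ge3/4$ in time
\[
\tO\big(n+m+W^2/\eps^2\big).
\]
Here $\tO$ hides a fixed power of $\log\big((n+m+W+\sum_v|\Gamma_v|)/\eps\big)$.
\end{thm}

In the classical model, strongly coupled groups of spins can be merged beforehand. This brings $W$ down to $O(n\log(n/\eps))$ and gives the following bound.

\begin{thm}\label{thm:classical}
There is a randomised algorithm which, given any nonnegative couplings and fields in \eqref{eq:ising} and $\eps\in(0,1/2]$, returns $\hat Z$ with $\mathbb P(|\hat Z/Z-1|\le\eps)\ge3/4$ in time
\[
\tO\big(m+n^2/\eps^2\big).
\]
Here $\tO$ hides a fixed power of $\log(n/\eps)$, with no dependence on the couplings or fields.
\end{thm}

\begin{rem}
With the normalisation of Section~\ref{sec:art} we have $W=O(\beta(n+m))$. Theorem~\ref{thm:quantum} then gives $\tO(n^4\beta^2/\eps^2)$ on all graphs. On graphs of bounded degree it gives $\tO(n^2\beta^2/\eps^2)$, which is quadratic in the space-time volume $n\beta$.
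\end{rem}

\begin{rem}
If the couplings are given as an $n\times n$ matrix and $\eps$ is fixed, Theorem~\ref{thm:classical} is optimal up to logarithms. Indeed, the zero matrix must be distinguished from one with a single coupling equal to $2$, and this takes $\Omega(n^2)$ reads.
\end{rem}

\section{Discussion}

We have shown that the near-quadratic cost of high-temperature annealing can be achieved at every temperature and on every graph. Two features of the method account for this. A proof of mixing must connect arbitrary pairs of configurations, whereas the derivative in the field involves only the open paths along which two configurations differ. Also, summing out the spin flips caused by the field leaves a process whose total flux does not grow with the number of time slices.

We do not claim that the quadratic cost is optimal for sparse graphs. Whether the subquadratic bounds known at weak coupling extend to all temperatures remains open. We have not optimised constants or logarithms, and we report no numerical experiments.

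\appendix

\section{Approximation of the trace}

We use the notation of Section~\ref{sec:setup}. The first lemma controls the discretisation error and the effect of inserting a single half.

\begin{lem}\label{lem:trotter}
For all $t\in[0,\tau]$ we have $z_t=(1+O(\Lambda^{-2}))\Tr e^{H_t}$, and for every half $o$ of every slot $k$,
\begin{equation}\label{eq:onehalf}
\sum_{y\not\ni k}\pi_t(y)\,r_t(y,o)\le2 .
\end{equation}
Moreover $z_\tau=(1+O(\Lambda^{-1}))Z$.
\end{lem}

\begin{proof}
Let $U$ be the product of $(I+\delta_iO_i)g$ over $M$ consecutive slots, starting at $k$. By cyclicity of the trace, $z_t=\Tr U^L$. The operator $U$ is a product of factors $I+\Xi_a$ with
\[
\sum_a\Xi_a=H_t/L,\qquad\sum_a\|\Xi_a\|\le(B+ns)/L\le\mu:=\Lambda^{-9}.
\]
So $U$ and $A:=e^{H_t/L}$ are both within $e^\mu-1-\mu\le\mu^2$ of $I+H_t/L$. It follows that $U=A(I+\Xi)$ with $\|\Xi\|\le3\mu^2$.

Since $A$ is positive definite, H\"older's inequality for Schatten norms gives
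\[
|\Tr(S\,AS_1AS_2\cdots AS_L)|\le\|S\|\,\|S_1\|\cdots\|S_L\|\,\Tr A^L
\]
for all operators $S,S_1,\dots,S_L$. Expanding $U^L$ with $S_i\in\{I,\Xi\}$, we obtain
\[
\big|\Tr(SU^L)-\Tr(Se^{H_t})\big|\le\big((1+3\mu^2)^L-1\big)\|S\|\Tr e^{H_t}=O(\Lambda^{-2})\,\|S\|\Tr e^{H_t}.
\]
Taking $S=I$ proves the first claim.

Next take $S=o$. Since $oO_k=0$, we have $\Tr(oU^L)=\sum_{y\not\ni k}\delta^y\omega_t(y+o)$. Since $\|o\|=1$, this is at most $(1+O(\Lambda^{-2}))\Tr e^{H_t}\le2z_t$, which is \eqref{eq:onehalf}.

Finally, $\|H_\tau-H\|\le n\Lambda^{-2}\le\Lambda^{-1}$, so $|\log\Tr e^{H_\tau}-\log Z|\le\Lambda^{-1}$.
\end{proof}

The matrix $g_v$ has eigenvalues $1\pm\lambda_v/N$, where $\lambda_v=\sqrt{\Gamma_v^2+s^2}\le N/2$. Its normalised powers are
\begin{equation}\label{eq:G}
G_v(\ell):=\frac{g_v^\ell}{(1+\lambda_v/N)^\ell}=\Pi_v+\vartheta_v^\ell(I-\Pi_v),
\end{equation}
where
\[
\Pi_v:=\frac12\Big(I+\frac{\Gamma_v\sigma^z+s\sigma^x}{\lambda_v}\Big),\qquad\vartheta_v:=\frac{N-\lambda_v}{N+\lambda_v}\le e^{-2\lambda_v/N}.
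\]
We use this formula to justify the initialisation.

\begin{lem}\label{lem:start}
We have $z_0=(1+O(\Lambda^{-1}))\tilde z$ and $\|\pi_0-\tilde\pi\|_{tv}=O(\Lambda^{-1})$.
\end{lem}

\begin{proof}
Here $s=\Lambda^6$. Put $\varphi(x):=w_0(x)/(\tilde z\tilde\pi(x))$. Both claims follow from $\tilde\pi(|\varphi-1|)=O(\Lambda^{-1})$, and
\begin{equation}\label{eq:split}
\tilde\pi(|\varphi-1|)=2\tilde\pi\big((1-\varphi)_+\big)+z_0/\tilde z-1 .
\end{equation}

By \eqref{eq:gaps}, $\varphi(x)$ is a product of one entry of $2G_v(\ell)$ for each of the $2|x|$ gaps, and of a factor $1+\vartheta_v^N\ge1$ for each qubit without halves. By \eqref{eq:G} and $s\ge\lambda_v-|\Gamma_v|$, every entry of $2G_v(\ell)$ is at least $(1-|\Gamma_v|/\lambda_v)(1-\vartheta_v^\ell)$.

Under $\tilde\pi$ the mean of $|x|$ is at most $W\le\Lambda$. The expected number of pairs in $x$ at cyclic distance at most $N\Lambda^{-4}$ is at most $W^2\Lambda^{-4}\le\Lambda^{-2}$. So with probability $1-O(\Lambda^{-1})$ we have $|x|\le\Lambda^2$, and all gaps are longer than $N\Lambda^{-4}$. On this event $\vartheta_v^\ell\le e^{-2\Lambda^2}$ for every gap. As $|\Gamma_v|/\lambda_v\le\Lambda^{-5}$, we get $\varphi(x)\ge(1-2\Lambda^{-5})^{2\Lambda^2}\ge1-4\Lambda^{-3}$. The first term in \eqref{eq:split} is therefore $O(\Lambda^{-1})$.

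It remains to bound $z_0/\tilde z$ from above. Let $Q:=\sum_v(I-\sigma^x_v)/2$. Its kernel is spanned by $|+\rangle^{\otimes n}$, and its other eigenvalues are at least $1$. Write a vector as $\psi=\psi_0+\psi_1$, with $\psi_0$ in this kernel and $\psi_1$ orthogonal to it. Since $\langle\psi_0,H\psi_0\rangle=W\|\psi_0\|^2$ and $\|H\|\le B$,
\[
\langle\psi,H\psi\rangle\le W\|\psi_0\|^2+2B\|\psi_0\|\|\psi_1\|+B\|\psi_1\|^2\le(W+B^2/s)\|\psi\|^2+(s+B)\langle\psi,Q\psi\rangle .
\]
Hence $H_0=H+ns-2sQ\le ns+W+B^2/s-(s-B)Q$. By monotonicity of eigenvalues,
\[
\Tr e^{H_0}\le e^{ns+W+B^2/s}\big(1+e^{-(s-B)}\big)^n=e^{ns+W+O(\Lambda^{-1})}.
\]
On the other hand, $\lambda_v\ge s$ and $\log(1+a)\ge a-a^2$ for $a\ge0$, so
\[
\log\tilde z\ge ns+W-ns^2/N-\sum_{k=1}^N\delta_k^2\ge ns+W-O(\Lambda^{-3}).
\]
Lemma~\ref{lem:trotter} now gives $z_0/\tilde z\le1+O(\Lambda^{-1})$.
\end{proof}

\section{A current along the annealing path}

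The next lemma is the main step. Exchanging two configurations along a path on which they differ is the switching method of \citet{GHS70} and \citet{Ai82}, which \citet{BG09} and \citet{CI10} extended to the quantum Ising model. Encoding a transition by a partly exchanged pair follows \citet{JS93}, and the use of half-edges follows \citet{Mc13}. \citet{RT25} use a related decomposition to prove mixing. We apply these ideas only to the derivative of $\pi_t$, and as a result no path length enters the bound.

\begin{lem}\label{lem:current}
The weights \eqref{eq:w} and rates \eqref{eq:rates} satisfy (A1) and (A2) with $\Phi=32W$.
\end{lem}

\begin{proof}
The flux is symmetric by \eqref{eq:local}. By \eqref{eq:onehalf}, its total is at most $2\sum_k4\delta_k=32W$. This proves (A1). We prove (A2) in four steps.

\medskip
\emph{Step 1: trajectories.} Expand the traces in the standard basis. For each qubit $v$ this introduces a cycle of $2N$ \emph{positions}. Consecutive positions are joined alternately by a \emph{slot link}, one for each slot, and by a \emph{wire link}, which carries the matrix $g_v$.

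A \emph{trajectory} $\eta$ assigns a spin in $\{0,1\}$ to every position, subject to one rule. If the two spins on the slot link $(v,k)$ differ, then slot $k$ must have a half on $v$ whose nonzero entry is indexed by these spins. We then say that $\eta$ \emph{uses} this half.

Let $\rho(\eta)$ be the product of the entries of the matrices $g_v$ over all wire links. Then
\begin{equation}\label{eq:expand}
\omega_t(\mathcal S)=\sum_{\eta\text{ uses exactly }\mathcal S}\rho(\eta).
\end{equation}
Let $D(\eta)$ be the number of wire links on which the spin changes. Only the off-diagonal entries of $g_v$ depend on $s$, so $\rho(\eta)$ is $s^{D(\eta)}$ times a constant.

Call $\eta$ \emph{complete} if it uses both halves or neither half of each slot, and let $x(\eta)$ be the set of slots it uses. Give each complete $\eta$ the probability $\delta^{x(\eta)}\rho(\eta)/z_t$. Then $x(\eta)\sim\pi_t$. Let $\eta,\eta'$ be independent with this law. Since $\mathrm d\log s/\mathrm dt=-1$,
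\begin{equation}\label{eq:cov}
\frac{\mathrm d}{\mathrm dt}\pi_t(f)=-\operatorname{Cov}\big(f(x(\eta)),D(\eta)\big)=-\mathbb E\big[f(x(\eta))\,(D(\eta)-D(\eta'))\big].
\end{equation}

\medskip
\emph{Step 2: the disagreement graph.} Let $\Delta$ be the set of positions at which $\eta$ and $\eta'$ differ. A link has exactly one end in $\Delta$ if and only if exactly one of the two trajectories changes spin on it.

Define a graph on $\Delta$ with two kinds of edges. Every link with both ends in $\Delta$ is a \emph{line edge}. If the links of the two halves of a slot $k$ each have exactly one end in $\Delta$, join these two ends by a \emph{cross edge} labelled $k$. This graph is determined by $\Delta$ alone.

Each position in $\Delta$ receives exactly one edge from its slot link. Indeed, if that link is not a line edge, then it carries a half used by exactly one trajectory, and by completeness the same holds for the other half of the slot. Each position receives at most one edge from its wire link. So the graph is a disjoint union of cycles and paths.

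The ends of the paths correspond bijectively to the wire links on which exactly one trajectory changes spin. Count such a link as $+1$ if that trajectory is $\eta$, and as $-1$ otherwise. Let $\xi_P\in\{-2,0,2\}$ be the sum over the two ends of a path $P$. Then
\[
D(\eta)-D(\eta')=\sum_P\xi_P .
\]

Suppose that $A\subseteq\Delta$ contains both ends or neither end of every line edge. \emph{Swapping on $A$} means exchanging the spins of $\eta$ and $\eta'$ at the positions in $A$. If a link meets $A$, then each of its ends is in $A$ or outside $\Delta$, so the two trajectories exchange their pairs of spins on that link. The other links are unchanged. Swapping therefore produces two trajectories, preserves $\Delta$ and $\rho(\eta)\rho(\eta')$, and is an involution. A used half passes to the other trajectory exactly when its link meets $A$.

\medskip
\emph{Step 3: definition of the current.} For each $\Delta$, fix an orientation of each of its paths. Let $P$ be a path whose cross edges are labelled $k_1,\dots,k_p$ in order. Let $x^P_i$ be the symmetric difference of $x(\eta)$ and $\{k_1,\dots,k_i\}$, for $0\le i\le p$.

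Swapping on all of $P$ transfers the slots $k_1,\dots,k_p$ whole. It therefore maps the complete pairs with a given $\Delta$ to themselves and preserves their probabilities. It also changes the sign of $\xi_P$ and replaces $x_0^P$ by $x_p^P$. Hence \eqref{eq:cov} becomes
\[
\frac{\mathrm d}{\mathrm dt}\pi_t(f)=\mathbb E\sum_P\frac{\xi_P}2\big(f(x_p^P)-f(x_0^P)\big)=\mathbb E\sum_P\frac{\xi_P}2\sum_{i=1}^p\big(f(x_i^P)-f(x_{i-1}^P)\big).
\]

For $k\notin y$, let $\mathcal E_{y,k}$ be the event that $k$ labels the $i$th cross edge of a path $P$ with $\{x_{i-1}^P,x_i^P\}=\{y,y+k\}$, for some $P$ and $i$. A slot labels at most one cross edge, and $|\xi_P/2|\le1$. Collecting terms, we get
\[
\frac{\mathrm d}{\mathrm dt}\pi_t(f)=\sum_k\sum_{y\not\ni k}\alpha_t(y,k)\big(f(y+k)-f(y)\big),\qquad|\alpha_t(y,k)|\le\mathbb P(\mathcal E_{y,k}).
\]
The coefficients $\alpha_t$ are finite signed sums of probabilities of pairs. They are continuous in $t$ and do not depend on $f$. Put $j_t(y,y+k)=-j_t(y+k,y):=\alpha_t(y,k)/2$, and $j_t:=0$ elsewhere. Condition (A2) will follow from
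\begin{equation}\label{eq:goal}
\mathbb P(\mathcal E_{y,k})\le2F_t(y,y+k).
\end{equation}

\medskip
\emph{Step 4: proof of \eqref{eq:goal}.} Take $(\eta,\eta')\in\mathcal E_{y,k}$. Deleting the cross edge $k=k_i$ splits its path into two parts. Let $A$ be the vertex set of the first part. No line edge leaves $A$, so we may swap on $A$. Call the result $(\zeta,\zeta')$. The map $(\eta,\eta')\mapsto(\zeta,\zeta')$ is injective on $\mathcal E_{y,k}$, because it preserves $\Delta$, and $\Delta$ and $k$ determine $A$.

The swap transfers the slots $k_1,\dots,k_{i-1}$ and exactly one half of $k$. So $\zeta$ uses exactly $y+o$, where $o$ is one of the halves of $k$, and $\zeta'$ uses exactly $y'+\bar o$ for some set of slots $y'\not\ni k$. Moreover,
\[
\delta^{x(\eta)}\rho(\eta)\cdot\delta^{x(\eta')}\rho(\eta')=\delta_k\cdot\delta^y\rho(\zeta)\cdot\delta^{y'}\rho(\zeta').
\]
Sum over all $(\zeta,\zeta')$ of this form, and apply \eqref{eq:expand} and then \eqref{eq:onehalf}. With $o$ ranging over the two halves of $k$, we obtain
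\[
\mathbb P(\mathcal E_{y,k})\le\delta_k\sum_o\frac{\delta^y\omega_t(y+o)}{z_t}\sum_{y'\not\ni k}\frac{\delta^{y'}\omega_t(y'+\bar o)}{z_t}\le2\delta_k\pi_t(y)\sum_or_t(y,o)=2F_t(y,y+k).\qedhere
\]
\end{proof}

\section{Proofs of the main results}

\subsection{The estimator and its implementation}

\begin{proof}[Proof of Proposition~\ref{prop:ais}]
Let $\mathbb P$ be the law of the simulated path $(X_t)$, and put $q_t(x):=\sum_yq_t(x,y)$. The density of a path under $\mathbb P$ is
\begin{equation}\label{eq:density}
\pi_0(x_0)\prod_{i=1}^{\mathcal J}Tq_{t_i}(x_{i-1},x_i)\;\exp\Big(-T\int_0^\tau q_t(X_t)\,\mathrm dt\Big).
\end{equation}
Let $\mathbb P^{\leftarrow}$ be the law of the path that starts from $\pi_\tau$ at time $\tau$ and runs backwards with rates $Tq_t$. Its density is \eqref{eq:density} with $\pi_\tau(x_{\mathcal J})$ in place of $\pi_0(x_0)$ and with each jump reversed. Symmetry of the flux gives Crooks's identity $\mathrm d\mathbb P^{\leftarrow}/\mathrm d\mathbb P=\hat R/R$. Hence
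\[
\mathbb E|\hat R/R-1|=2\|\mathbb P-\mathbb P^{\leftarrow}\|_{tv}.
\]

Put $\theta_t:=j_t/(TF_t)$, with $0/0=0$, so that $|\theta_t|\le1/T$. Let $\mathbb Q$ be the law of the process started from $\pi_0$ with rates $q_t^*:=Tq_t(1+\theta_t)$. We have $\pi_t(x)q_t^*(x,y)=TF_t(x,y)+j_t(x,y)$. Since $F_t$ is symmetric, (A2) says that $\pi_t$ solves the forward equation of this process. So $X_t\sim\pi_t$ under $\mathbb Q$ for all $t$. Since $j_t$ is antisymmetric,
\[
\mathbb E_{\mathbb Q}\mathcal J=T\int_0^\tau\sum_{x,y}F_t(x,y)\,\mathrm dt\le T\Phi\tau .
\]
Comparing path densities, and using $(1+\theta)\log(1+\theta)-\theta\le\theta^2$, we find
\[
\mathrm{KL}(\mathbb Q\,\|\,\mathbb P)=\int_0^\tau\sum_{x,y}TF_t\,\big[(1+\theta_t)\log(1+\theta_t)-\theta_t\big]\,\mathrm dt\le\frac{\Phi\tau}T .
\]

Read backwards in time, $\mathbb Q$ is the jump process started from $\pi_\tau$ whose rate from $x$ to $y$ is
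\[
\pi_t(y)q_t^*(y,x)/\pi_t(x)=Tq_t(x,y)\big(1-\theta_t(x,y)\big).
\]
The same calculation therefore gives $\mathrm{KL}(\mathbb Q\,\|\,\mathbb P^{\leftarrow})\le\Phi\tau/T$. By Pinsker's inequality, $\mathbb Q$ is within total variation distance $\sqrt{\Phi\tau/(2T)}=\gamma/4$ of both $\mathbb P$ and $\mathbb P^{\leftarrow}$. The first claim follows from the triangle inequality. The second follows from Markov's inequality under $\mathbb Q$.
\end{proof}

There are far too many slots to list, and the rates depend on time. The next lemma shows that both difficulties cost only logarithmic factors.

\begin{lem}\label{lem:sim}
With the choices \eqref{eq:w} and \eqref{eq:rates}, Algorithm~\ref{alg:ais}, stopped after at most $\mathcal J_{\max}$ jumps, can be run in expected time $(n+m+|x_0|+\mathcal J_{\max})(\log\Lambda)^{O(1)}$.
\end{lem}

\begin{proof}
We first record two properties of the entries of $G_v(\ell)$ for $1\le\ell\le N$, dropping the index $v$. By \eqref{eq:G},
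\[
G_{ii}=\Pi_{ii}+\vartheta^\ell(1-\Pi_{ii})\ge\Pi_{ii}\ge\frac{s^2}{4\lambda^2},\qquad G_{01}=G_{10}=\frac s{2\lambda}(1-\vartheta^\ell)\ge\frac s{2N}.
\]
So each entry is monotone in $\ell$ and lies in $[\Lambda^{-O(1)},1]$.

The second property is $|\partial_t\log G_{ij}|\le6$. To see it, write $\vartheta^\ell=e^{-a}$ with $a=2\ell\operatorname{artanh}(\lambda/N)$. From $|\partial_t\lambda|=s^2/\lambda$ and $\lambda\le N/2$ we get $|\partial_ta|\le2as^2/\lambda^2$. For the diagonal entries it suffices to note that
\[
|\partial_t\vartheta^\ell|\le2ae^{-a}\frac{s^2}{\lambda^2}\le4\Pi_{ii},\qquad|\partial_t\Pi_{ii}|=\frac{|\Gamma|s^2}{2\lambda^3}\le2\Pi_{ii}.
\]
For the others, $|\partial_t\log(s/\lambda)|\le1$ and $|\partial_t\log(1-e^{-a})|\le2a/(e^a-1)\le2$.

If the half $o$ splits a gap into lengths $\ell_1$ and $\ell_2$, then by \eqref{eq:gaps} the ratio $r_t(x,o)$ is an entry of $G(\ell_1)$, times an entry of $G(\ell_2)$, divided by an entry of $G(\ell_1+\ell_2)$. If its qubit carries no half of $x$, then $r_t(x,o)=G_{01}(N)/\Tr G(N)$, and we treat the whole cycle as one gap. In both cases $|\partial_t\log r_t|\le18$. Divide $[0,\tau]$ into $O(\log\Lambda)$ epochs of length at most $1/18$. Within an epoch, each $r_t(x,o)$ changes by a factor of at most $e$.

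Regard each summand in \eqref{eq:rates} as a separate clock attached to a half. Fix a gap on qubit $v$ and a sign $\pm$, and consider the insertion clocks of the halves $\sigma_v^\pm$ at slots strictly inside the gap. None of these slots belongs to $x$. At the start of the epoch, $r_t(x,o)$ is a constant times two monotone functions of the position of the slot in the gap, each with values in $[\Lambda^{-O(1)},1]$. By binary search, cut the gap into $O(\log\Lambda)$ blocks on which each function varies by a factor of at most $2$.

On a block, the rates $T\delta_kr_t(x,o)$ are then bounded throughout the epoch by $T\delta_k\bar r$, for a computable number $\bar r$, and this bound is tight up to an absolute constant. For each pair $(v,\pm)$, store the partial sums of the relevant $\delta_k$ over one period. This takes $O(n+m)$ space in all. We can then compute the total bound for a block, and draw one of its slots with probability proportional to $\delta_k$, in polylogarithmic time. Each deletion clock depends only on the gaps adjacent to its half, and is bounded separately in the same way.

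Keep the halves of $x$ on each qubit in a balanced search tree. Keep the bounds for the blocks and the deletion clocks in a balanced tree with partial sums. Propose jumps at the bounding rates, and accept each with probability equal to the true rate divided by its bound. This thinning simulates the process exactly.

Each proposal is accepted with at least constant probability. An accepted jump changes $O(1)$ gaps and deletion clocks, so it costs polylogarithmic time. At the start of each epoch we rebuild the structure in time $(n+|x|)(\log\Lambda)^{O(1)}$, and $|x|\le|x_0|+\mathcal J_{\max}$. Finally, each factor of the product in $\hat R$ is given by \eqref{eq:local}, and the two remaining weights are given by \eqref{eq:gaps}.
\end{proof}

\subsection{The quantum model}

\begin{proof}[Proof of Theorem~\ref{thm:quantum}]
Remove $h$ as in Section~\ref{sec:setup}, which doubles $Z$, and run Algorithm~\ref{alg:main}. By Lemma~\ref{lem:current}, Proposition~\ref{prop:ais} applies, with $\gamma\le\eps/40$. If $x_0$ had law $\pi_0$, the probability that $|\hat R/R-1|>\eps/2$ or that the algorithm gives up would be at most $1/20+1/20+1/320$. By Lemma~\ref{lem:start}, starting from $\tilde\pi$ adds $O(\Lambda^{-1})$. The total is below $1/8$ when $C$ is large.

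Outside this event, Lemmas~\ref{lem:trotter} and~\ref{lem:start} give
\[
\frac{\hat Z}Z=\frac{\tilde z}{z_0}\cdot\frac{\hat R}R\cdot\frac{z_\tau}Z=\big(1+O(\Lambda^{-1})\big)\frac{\hat R}R\in[1-\eps,1+\eps].
\]

Computing $\tilde z$ takes time $O(n+m)$. We draw $x_0$ by geometric skips within each of the $M$ residue classes of slots. This takes time $\tO(m+|x_0|)$, and $\mathbb E|x_0|\le W$. The limit on the number of jumps is $20T\Phi\tau=\tO(1+W^2/\eps^2)$. By Lemma~\ref{lem:sim}, the expected running time is $\tO(n+m+W^2/\eps^2)$. Stopping at eight times this bound adds at most $1/8$ to the probability of failure.
\end{proof}

\subsection{The classical model}

\citet{FGZ26} use cut sparsification to remove the dependence on $m$ from sampling. We instead contract edges, using the percolation estimate behind the sampling lemma of \citet{KKT95}.

\begin{proof}[Proof of Theorem~\ref{thm:classical}]
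As before, we may assume $h=0$. Let $\kappa:=\lceil\log_2(4n/\eps)\rceil$. Consider the percolation in which each edge $e$ is open independently with probability $1-\exp(-J_e/\kappa)$. Let $p_e$ be the probability that the endpoints of $e$ are not connected by open edges.

By Hoeffding's inequality, $O(\log n)$ independent percolations estimate all the $p_e$ within $1/8$, with probability at least $0.99$. This takes time $\tO(n+m)$. Mark the edges whose estimate is at most $3/8$. When the estimates are accurate, marked edges have $p_e\le1/2$ and unmarked edges have $p_e\ge1/4$.

We first bound the total coupling of the unmarked edges. Open each edge at an independent exponential time of rate $J_e/\kappa$. Components merge at a rate equal to the sum of $J_e/\kappa$ over the edges whose endpoints are not yet connected. At every time in $[0,1]$, the mean of this rate is at least $\sum_eJ_ep_e/\kappa$. There are fewer than $n$ merges, so $\sum_eJ_ep_e\le\kappa n$. Hence
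\begin{equation}\label{eq:sparse}
\sum_{e\text{ unmarked}}J_e\le4\kappa n .
\end{equation}

Next we show that the marked edges can be contracted. By \citet{ES88}, the Ising spins can be coupled with a random set $\mathcal A\subseteq E$ so that they are constant on each component of $(V,\mathcal A)$. The law of $\mathcal A$ is proportional to $2^{c(\mathcal A)}\prod_{e\in\mathcal A}(\exp(2J_e)-1)$, where $c(\mathcal A)$ is the number of components.

Given the states of the other edges, $e$ belongs to $\mathcal A$ with probability at least $\tanh J_e\ge1-\exp(-J_e)$. So $\mathcal A$ stochastically dominates the union of $\kappa$ independent copies of our percolation. The spins at the ends of a marked edge therefore differ with probability at most $2^{-\kappa}$. By a union bound over a spanning forest of the marked edges, the spins agree across every marked edge with probability at least $1-n2^{-\kappa}\ge1-\eps/4$.

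Thus the part of the sum \eqref{eq:ising} in which they all agree lies in $[(1-\eps/4)Z,Z]$. Contract the marked edges, and merge parallel edges by adding their couplings. That part of the sum equals $\exp(\sum J_e)\,Z'$, where the sum is over the edges that became loops, and $Z'$ is the partition function of the contracted graph without its loops.

By \eqref{eq:sparse}, the contracted graph has $W\le4\kappa n$. Theorem~\ref{thm:quantum} therefore estimates $Z'$ within relative error $\eps/2$ in time $\tO(m+n^2/\eps^2)$, and all the hidden logarithms are $O(\log(n/\eps))$. Taking the median of a constant number of runs raises the success probability of this step to $0.9$, which completes the proof.
\end{proof}

\subsection{Role of the assumptions}

The conditions $|K_{uv}|\le J_{uv}$ and $h_v\ge0$ make the coefficients $b_k$ nonnegative, and the signs of the $\Gamma_v$ play no role. Self-adjointness of $H$ gives the bound \eqref{eq:onehalf}. This bound says only that a one-spin expectation is bounded, which is why the argument is unaffected by phase transitions. The absence of $\sigma^z_u\sigma^z_v$ terms is essential to our proof. With such terms the weight of a trajectory would not factorise over the qubits, and swapping would not preserve $\rho(\eta)\rho(\eta')$. Our results therefore do not cover the Heisenberg ferromagnet.

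\end{document}
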